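\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amssymb, amsfonts, amsthm, amsmath}
\usepackage[english]{babel}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Sd}{\mathbf{S}^{d-1}}
\newcommand{\norm}[1]{{\left\Vert #1 \right\Vert}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

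\title{The frontier of $d$-dimensional branching Brownian motion in~every~direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the frontier of a branching Brownian motion in $\R^d$, $d\geq 2$, in all directions at once. We prove that almost surely the Lalley--Sellke ergodic theorem holds in every direction. The random shift is lower semicontinuous on the sphere, and is infinite on a set of Hausdorff dimension $d-2$. We then find all the pairs of lower and upper logarithmic corrections that occur in some direction, and the Hausdorff dimension of the set of directions realising each pair. In particular, the best correction that one direction can sustain at all large times is $\frac{d-3-2\sqrt{d-1}}{2\sqrt2}\log t$, which is positive if and only if $d\geq 9$. We also show that the limit of the derivative martingale belongs to $L^p$ for every $p<\frac{d-1}{d-2}$, which answers a question of Graham, Mytnik and Ryzhik.
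\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $d\geq 2$. In a \textit{$d$-dimensional branching Brownian motion} (BBM), one individual leaves the origin of $\R^d$ at time $0$. Each individual moves as a standard Brownian motion, and is replaced at rate $1$ by two children that evolve independently from their birthplace. We denote by $\calN_t$ the population at time $t$, by $(X_s(u),s\leq t)$ the ancestral path of $u\in\calN_t$, and by $(\calF_t)$ the natural filtration. Our object is the support function of the convex hull of the population,
\[
  M_t(\theta)=\max_{u\in\calN_t}X_t(u)\cdot\theta,\qquad\theta\in\Sd.
\]

For a fixed $\theta$, this is the maximum of a one-dimensional BBM. Bramson \cite{Bra78,Bra83} proved that $M_t(\theta)-m_t$ converges in law, where $m_t=\sqrt2t-\frac{3}{2\sqrt2}\log t$. Lalley and Sellke \cite{LaS87} described the limit in terms of the derivative martingale
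\[
  Z_t(\theta)=\sum_{u\in\calN_t}V^\theta_t(u)e^{-V^\theta_t(u)},\qquad\text{where}\quad V^\theta_t(u)=2t-\sqrt2X_t(u)\cdot\theta,
\]
which converges a.s.\ to some $Z(\theta)\in(0,+\infty)$. They conjectured, and Arguin, Bovier and Kistler \cite{ABK13} proved (see also \cite{Fla25}), that for a constant $c_*>0$, almost surely,
\begin{equation}
  \label{eqn:ergodic}
  \lim_{T\to+\infty}\frac1T\int_0^T\ind{M_t(\theta)-m_t\leq x}\,dt=\exp\left(-c_*Z(\theta)e^{-\sqrt2x}\right)\quad\text{for all }x\in\R.
\end{equation}
The almost sure fluctuations are larger. Define $\lambda_t(\theta)$ for $t>1$ by
\[
  M_t(\theta)=\sqrt2t+\frac{\lambda_t(\theta)}{2\sqrt2}\log t.
\]
Hu and Shi \cite{HuS09} for branching random walks, and Roberts \cite{Rob13} for the BBM, showed that for a fixed $\theta$,
\begin{equation}
  \label{eqn:hushi}
  \liminf_{t\to+\infty}\lambda_t(\theta)=-3\quad\text{and}\quad\limsup_{t\to+\infty}\lambda_t(\theta)=-1\quad\text{a.s.}
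\end{equation}

These statements do not describe the whole frontier. Mallein \cite{Mal15} proved that the maximal displacement $R_t=\max_\theta M_t(\theta)$ is tight around $\sqrt2t+\frac{d-4}{2\sqrt2}\log t$, and suggested to view the convex hull as a ball of radius $m_t$ carrying spikes of logarithmic height. The highest spikes at a given time are now well understood. Kim, Lubetzky and Zeitouni \cite{KLZ23} obtained the limit law of $R_t$, Berestycki, Kim, Lubetzky, Mallein and Zeitouni \cite{BKLMZ24} the extremal process, and Kim and Zeitouni \cite{KiZ24} the shape of the population near an extremal individual.

Less is known about the lasting effect of the spikes. Stasi\'nski, Berestycki and Mallein \cite{SBM21} proved that $Z_t(\theta)$ converges for Lebesgue almost every $\theta$ to an integrable function, and pointed out that the spikes obstruct uniform convergence. The work closest to ours is by Graham, Mytnik and Ryzhik \cite{GMR26}. They found an integral test for the upper envelope of $R_t$, and deduced that a.s., for every non-empty open set $O\subset\Sd$,
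\begin{equation}
  \label{eqn:gmr}
  \norm{Z}_{L^p(O)}=+\infty\quad\text{for all }p\geq\tfrac{d-1}{d-2},
\end{equation}
where $\frac{d-1}{d-2}=+\infty$ if $d=2$. They asked whether this threshold is sharp. In these works $Z$ is only defined up to a null set of directions.

We describe here the frontier in every direction. Our first result is that \eqref{eqn:ergodic} has no exceptional direction, provided $Z$ is allowed to be infinite.

\begin{theorem}
\label{thm:shape}
Almost surely, there is a lower semicontinuous function $Z:\Sd\to(0,+\infty]$ such that for every $\theta\in\Sd$,
\begin{enumerate}
  \item $Z_t(\theta)\to Z(\theta)$ as $t\to+\infty$ along a set of times of density one, which may depend on $\theta$;
  \item the ergodic theorem \eqref{eqn:ergodic} holds, with the convention $e^{-\infty}=0$.
\end{enumerate}
\end{theorem}

In contrast, \eqref{eqn:hushi} has many exceptional directions, and our second result classifies them. Set
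\[
  a(\theta)=3+\liminf_{t\to+\infty}\lambda_t(\theta)\quad\text{and}\quad b(\theta)=\limsup_{t\to+\infty}\lambda_t(\theta).
\]
Thus $a(\theta)$ measures the lead over $m_t$ that is kept at all large times, and $b(\theta)$ the lead over $\sqrt2t$ that is reached infinitely often. For $a,b\in[-\infty,+\infty]$, let
\[
  \gamma(a,b)=\begin{cases}b+1&\text{if }a=0\text{ and }-1\leq b<+\infty,\\[2pt] b+\dfrac{b}{b-a}&\text{if }0<a<b<+\infty,\\[6pt]+\infty&\text{otherwise.}\end{cases}
\]
We write $\dim$ for the Hausdorff dimension.

\begin{theorem}
\label{thm:spectrum}
Almost surely, $\gamma(a(\theta),b(\theta))\leq d-1$ for every $\theta\in\Sd$. Conversely, let $(a,b)$ satisfy $\gamma(a,b)\leq d-1$. Almost surely, for every non-empty open set $O\subset\Sd$, the set $\{\theta\in O:a(\theta)=a,\ b(\theta)=b\}$ is non-empty and
\[
  \dim\{\theta\in O:a(\theta)=a,\ b(\theta)=b\}=d-1-\gamma(a,b).
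\]
\end{theorem}

\begin{corollary}
\label{cor:lead}
For any $0<a\leq(\sqrt{d-1}-1)^2$, we have $\dim\{\theta:a(\theta)=a\}=d-1-(1+\sqrt a)^2$ a.s. Moreover, for any $d\geq2$,
\[
  \max_{\theta\in\Sd}\ \liminf_{t\to+\infty}\frac{M_t(\theta)-\sqrt2t}{\log t}=\frac{d-3-2\sqrt{d-1}}{2\sqrt2}\quad\text{a.s.}
\]
\end{corollary}

\begin{remark}
There is therefore a direction with a permanent logarithmic lead over $m_t$ if and only if $d\geq3$. There is a direction in which $M_t(\theta)\geq\sqrt2t$ at all large times if and only if $d\geq9$, although $R_t-\sqrt2t\to+\infty$ in probability as soon as $d\geq5$.
\end{remark}

Our last result concerns the singularities of $Z$. It gives the size of the set left aside in \cite{SBM21}, and answers the question of \cite{GMR26}.

\begin{theorem}
\label{thm:singular}
The following holds almost surely.
\begin{enumerate}
  \item The set $\{Z=+\infty\}$ is a dense $G_\delta$. This set, and the set of directions in which $Z_t(\theta)$ has no finite limit as $t\to+\infty$, both have dimension $d-2$ in every non-empty open subset of $\Sd$.
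  \item For $p\in[1,+\infty]$, we have $Z\in L^p(\Sd)$ if and only if $p<\frac{d-1}{d-2}$.
\end{enumerate}
\end{theorem}

The value of $\gamma$ can be understood as follows. As observed in \cite{Mal15}, at time $t$ the sphere consists of about $t^{(d-1)/2}$ cells of diameter $t^{-1/2}$, in each of which the frontier is essentially one-dimensional. In a given cell, some individual reaches $\sqrt2s+\frac{b}{2\sqrt2}\log s$ at a time $s\in[t,2t]$ with probability about $t^{-b/2}t^{-1/2}$. The first factor pays for the height of this record and the second for its date. The descendants of this individual keep a lead $\frac{b}{2\sqrt2}\log t$ over Bramson's centring, which sustains the exponent $a$ until time $t^{b/a}$. Records must therefore have been set around times $t,t^{a/b},t^{(a/b)^2},\ldots$ The costs of their heights telescope, while each date has to be paid for. The total cost is $t^{-\gamma/2}$, with $\gamma=b+\sum_{j\geq0}(a/b)^j$.

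Theorem \ref{thm:shape} rests on an asymmetry. A late upward jump of the truncated derivative martingale has polynomially small probability, so it may occur in some direction. A downward move, or a large number of separate jumps on the same time scale, is too unlikely to occur in any direction. Hence $Z_t(\theta)$ is almost increasing, uniformly in $\theta$, once a few short time intervals are removed.

Several ideas are borrowed. The derivative martingale was split into a concentrated killed part and rare jumps by Berestycki, Berestycki and Schweinsberg \cite{BBS13} and by Maillard and Pain \cite{MaP19}, and such jumps are the source of \eqref{eqn:gmr} in \cite{GMR26}. Geometric sequences of records appear in the work of Bugeaud and Liao \cite{BuL16} on uniform Diophantine approximation. We sample exceptional directions by the method of Kahane and Peyri\`ere \cite{KaP76}, much as Hammond, Pete and Schramm \cite{HPS15} sample exceptional times in dynamical percolation.

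Throughout, $C$ is a large constant whose value may vary. It may depend on $d$ and on the parameters fixed in a proof, but not on time or direction. We write $\sigma$ for the uniform probability measure on $\Sd$, $x\wedge y=\min(x,y)$ and $x_+=\max(x,0)$.

Section \ref{sec:lemmas} collects one-dimensional and geometric estimates. Theorem \ref{thm:shape} is proved in Section~\ref{sec:shape}. The upper bound of Theorem \ref{thm:spectrum} is obtained in Section \ref{sec:upper} by counting records, and its lower bound in Section \ref{sec:lower} by a second moment computation. Theorem \ref{thm:singular} is deduced in Section \ref{sec:singular}.

\section{Preliminary lemmas}
\label{sec:lemmas}

For $\theta\in\Sd$, $t\geq0$ and $\ell\in\R$, we set
\begin{align*}
  I_t(\theta)&=\min_{u\in\calN_t}V^\theta_t(u)=2t-\sqrt2M_t(\theta),& H_t(\theta)&=\max_{s\leq t}\,(-I_s(\theta)),\\
  W_t(\theta)&=\sum_{u\in\calN_t}e^{-V^\theta_t(u)},& D^\ell_t(\theta)&=\sum_{u\in\calN_t}(V^\theta_t(u)-\ell)_+e^{-V^\theta_t(u)}.
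\end{align*}
Note that $\lambda_t=-2I_t/\log t$. We call $H_t\geq0$ the record at time $t$, and write $\tau_h=\inf\{t:H_t\geq h\}$. The direction is omitted from the notation when it is fixed, as it is until Section \ref{subsec:geometry}.

\subsection{The many-to-few lemmas}

Let $S$ be a real Brownian motion with $S_0=0$ and $\E(S_t^2)=2t$. The many-to-one lemma (see \cite{HaR17}) and the Girsanov theorem give, for any measurable $F\geq0$,
\begin{equation}
  \label{eqn:manytoone}
  \E\Big[\sum_{u\in\calN_t}e^{-V_t(u)}F(V_s(u),s\leq t)\Big]=\E\left[F(S_s,s\leq t)\right].
\end{equation}
If $B$ and $B^{(s)}$ are $d$-dimensional Brownian motions on $[0,t]$ that agree until time $s$ and move independently afterwards, the many-to-two lemma reads
\begin{equation}
  \label{eqn:manytotwo}
  \E\Big[\sum_{u\neq v\in\calN_t}F(X(u),X(v))\Big]=2\int_0^te^{2t-s}\E\big[F(B,B^{(s)})\big]ds.
\end{equation}

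By \eqref{eqn:manytoone}, $W$ is a positive martingale. Doob's inequality yields, for any $h\in\R$,
\begin{equation}
  \label{eqn:doob}
  \P\left(\exists t\geq s:I_t\leq-h\mid\calF_s\right)\leq\P\Big(\sup_{t\geq s}W_t\geq e^h\Bigm|\calF_s\Big)\leq e^{-h}W_s.
\end{equation}
By the reflection principle, $\P(\min_{s\leq r}S_s\geq-z)\leq zr^{-1/2}$ for $z\geq 0$. With \eqref{eqn:manytoone}, we obtain
\begin{equation}
  \label{eqn:ballot}
  \E\left[W_{s+r}\ind{H_{s+r}\leq h}\mid\calF_s\right]\leq r^{-1/2}D^{-h}_s.
\end{equation}
By the strong Markov property, $s$ may be a stopping time in \eqref{eqn:doob} and \eqref{eqn:ballot}.

\subsection{The tail of the maximum in a fixed direction}

The following estimates originate in \cite{Bra83}. They are Lemma 4.1 and Corollary 1.2 of Chataignier \cite{Cha25}, written in our normalisation and slightly weakened.

\begin{lemma}
\label{lem:tail}
There exists $C>0$ such that for any $r\geq2$ and $y\in\R$,
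\begin{equation}
  \label{eqn:tailBound}
  \P\left(I_r<\tfrac32\log r-y\right)\leq C(1+y_+)e^{-y-y_+^2/(8r)}.
\end{equation}
Moreover, there exists $c_*>0$ such that if $y_r\to+\infty$ as $r\to+\infty$, then uniformly in $y\in[y_r,r^{2/3}]$,
\begin{equation}
  \label{eqn:tailSharp}
  \P\left(I_r<\tfrac32\log r-y\right)=(c_*+o(1))\,ye^{-y-y^2/(4r)}.
\end{equation}
\end{lemma}

\subsection{Concentration of killed martingales}

For $s\leq t$, let $\calN^\ell_{s,t}$ be the set of $u\in\calN_t$ such that $V_r(u)>\ell$ for all $r\in[s,t]$, and
\[
  D^\ell_{s,t}=\sum_{u\in\calN^\ell_{s,t}}(V_t(u)-\ell)e^{-V_t(u)}.
\]
We have $D^\ell_{s,s}=D^\ell_s$ and $D^\ell_{s,t}\leq D^\ell_t$. We call a function $f(t,z)$ \textit{harmonic} on a time interval if $f(t,0)=0$ and $f(t,S_t)$, stopped when $S$ hits $0$, is a martingale on this interval from any starting point $z>0$. We use $f(t,z)=z$, as well as
\begin{equation}
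  \label{eqn:defHarmonic}
  f_n(t,z)=\Big(\frac{n}{n-t}\Big)^{3/2}z\,e^{-z^2/(4(n-t))}.
\end{equation}
The latter solves $\partial_tf+\partial_z^2f=0$, and is bounded, hence harmonic, on $[0,t_1]$ for any $t_1<n$.

\begin{lemma}
\label{lem:concentration}
There exists $C>0$ such that the following holds for all $h,\ell\geq0$, $y>0$ and $\delta\in(0,1]$.
\begin{enumerate}
  \item We have $\P\left(\exists t\geq0:H_t\leq h,\ D^{-h-1}_t\geq ye^h\right)\leq2e^{-y/150}$.
  \item Let $f$ be harmonic on $[s,t_1]$, with $0\leq f(t,z)\leq Az$, and $Y_t=\sum_{u\in\calN^\ell_{s,t}}f(t,V_t(u)-\ell)e^{-V_t(u)}$. Then
  \[
    \P\Big(\sup_{t\in[s,t_1]}|Y_t-Y_s|>A\delta(1+D^\ell_s)\Bigm|\calF_s\Big)\leq2\exp\left(-\delta^2e^\ell(1+D^\ell_s)/C\right).
  \]
  \item With probability at least $1-C\delta^{-3}\exp(-\delta^2e^\ell/C)$, we have $1+D^\ell_t\geq(1-2\delta)(1+D^\ell_s)$ for all $s\leq t$.
\end{enumerate}
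\end{lemma}

\begin{proof}
For $z\geq0$, let $\phi(z)=\frac1{25}(z+1-e^{-z/2})e^{-z}$. We have $\frac1{25}ze^{-z}\leq\phi(z)\leq\frac3{50}ze^{-z}$. As $z^2e^{-z/2}\leq16e^{-2}$,
\[
  \phi''+2\phi'+\phi+\phi^2=-\tfrac1{100}e^{-3z/2}+\phi^2\leq0.
\]
The motion of $V$ has generator $\partial_z^2+2\partial_z$, and $\phi(0)=0$. By It\^o's formula, for any $\ell\in\R$,
\[
  \Pi_t=\prod_{u\in\calN^\ell_{s,t}}\big(1+\phi(V_t(u)-\ell)\big),\qquad t\geq s,
\]
is a positive local supermartingale, hence a supermartingale given $\calF_s$. Since $\log(1+\phi)\geq\phi/2$, we have $\log\Pi_t\geq e^\ell D^\ell_{s,t}/50$.

Take $s=0$ and $\ell=-h-1$. Then $\Pi_0\leq2$, and $D^\ell_{0,t}=D^\ell_t$ on $\{H_t\leq h\}$. The maximal inequality for $\Pi$ gives (i).

To prove (ii), we may assume that $A=1$, and we work conditionally on $\calF_s$. By \eqref{eqn:manytoone}, $Y$ is a martingale. Write $e^\ell Y_{t_1}=\sum_v\zeta_v$, where $\zeta_v\geq 0$ is the contribution of the descendants of $v\in\calN^\ell_{s,s}$, and set $z_v=V_s(v)-\ell$. The $\zeta_v$ are independent. The supermartingale above, restricted to the descendants of $v$, shows that $\E(e^{\zeta_v/50}-1)\leq\phi(z_v)\leq z_ve^{-z_v}$. There is $C_1\geq50$ such that $e^{\beta x}-1-\beta x\leq C_1\beta^2(e^{x/50}-1)$ for all $x\geq0$ and $|\beta|\leq1/100$. Consequently
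\[
  \log\E\left[e^{\beta e^\ell(Y_{t_1}-Y_s)}\right]\leq\sum_v\E\left[e^{\beta\zeta_v}-1-\beta\zeta_v\right]\leq C_1\beta^2e^\ell D^\ell_s.
\]
Doob's inequality with $\beta=\pm\delta/(2C_1)$ gives (ii).

When $f(t,z)=z$, we may let $t_1\to+\infty$ in (ii) and take for $s$ a stopping time. We use the times $s_j=\inf\{t:D^\ell_t\geq j\delta\}$, $j\geq0$. Outside an event of probability at most $2\sum_{j}\exp(-\delta^2e^\ell(1+j\delta)/C)$, for all $j$ and $t\geq s_j$,
\[
  1+D^\ell_t\geq1+D^\ell_{s_j,t}\geq(1-\delta)(1+j\delta).
\]
Given $s\leq t$, we choose $j=\lfloor D^\ell_s/\delta\rfloor$. Then $s_j\leq s$ and $1+j\delta\geq(1-\delta)(1+D^\ell_s)$, which proves (iii).
\end{proof}

We apply (i) together with the observation that on $\{H_t\leq h\}$, for any $x\geq0$,
\begin{equation}
  \label{eqn:domination}
  W_t\leq D^{-h-1}_t,\qquad Z_t\leq D^{-h-1}_t\quad\text{and}\quad D^{-x}_t\leq(1+x)D^{-h-1}_t.
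\end{equation}

\subsection{Geometry estimates}
\label{subsec:geometry}

For $\delta\in(0,1]$, we fix a set $\calU(\delta)\subset\Sd$ with $\#\calU(\delta)\leq C\delta^{1-d}$, and a map $\pi_\delta:\Sd\to\calU(\delta)$ such that $\norm{\pi_\delta(\theta)-\theta}\leq\delta$. On the time scale $T$ we use two meshes. The mesh $T^{-2}$ is used when any polynomial number of directions is affordable, and the mesh $T^{-1/2}$ is used to compute dimensions.

\begin{lemma}
\label{lem:geometry}
Almost surely, the following holds for all large $T$ and all $\theta,\theta'\in\Sd$.
\begin{enumerate}
  \item For $t\leq T$, we have $R_t\leq2T$, $W_t(\theta)\leq T^d$ and $H_t(\theta)\leq d\log T$.
  \item If $\norm{\theta-\theta'}\leq T^{-2}$ and $t\leq3T$, then $|V^\theta_t(u)-V^{\theta'}_t(u)|\leq9/T$ for all $u\in\calN_t$. Moreover, $W_t(\theta')\leq2W_t(\theta)$ and, for any $\ell\in[0,\log T]$,
  \begin{equation}
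    \label{eqn:transfer}
    |Z_t(\theta)-D^\ell_t(\theta')|\leq CW_t(\theta)\log T+CD^\ell_t(\theta')/T.
  \end{equation}
  \item If $\norm{\theta-\theta'}\leq T^{-1/2}$ and $t\leq T$, then
  \[
    |I_t(\theta)\wedge(2\log T)-I_t(\theta')\wedge(2\log T)|+|H_t(\theta)-H_t(\theta')|\leq C\sqrt{\log T}.
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many directions $\theta_i$ such that $\norm x\leq\frac43\max_ix\cdot\theta_i$ on $\R^d$. By \eqref{eqn:doob}, $M_t(\theta_i)-\sqrt2t$ is a.s.\ bounded from above, which gives the bound on $R_t$. It follows that $W_t(\theta')\geq e^{-3}W_t(\theta)$ whenever $t\leq T$ and $\norm{\theta-\theta'}\leq1/T$, so $W_t(\theta)\leq CT^{d-1}\int W_t\,d\sigma$. The positive martingale $\int W_t\,d\sigma$ is a.s.\ bounded, and $e^{-I_t}\leq W_t$. This proves (i).

The first two claims of (ii) follow from $R_t\leq6T$. The first one also gives
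\[
  |D^\ell_t(\theta)-D^\ell_t(\theta')|\leq C\big(D^\ell_t(\theta')+W_t(\theta')\big)/T.
\]
As $|Z_t(\theta)-D^\ell_t(\theta)|\leq(\ell+H_t(\theta))W_t(\theta)$, we obtain \eqref{eqn:transfer}.

Finally, let $t\leq T$, $u\in\calN_t$ and write $X_t(u)=\rho v$ with $\rho\geq0$ and $v\in\Sd$. We have
\[
  V^\theta_t(u)+d\log T=\big(2t-\sqrt2\rho+d\log T\big)+\tfrac{\rho}{\sqrt2}\norm{\theta-v}^2.
\]
By (i), the first term is non-negative and $\rho\leq2T$. The square root of this expression is therefore a $\sqrt{2T}$-Lipschitz function of $\theta$. So is $\big(I_t(\theta)\wedge(2\log T)+d\log T\big)^{1/2}$, which is moreover bounded by $C\sqrt{\log T}$. This gives the bound on $I_t$ in (iii). The bound on $H_t$ follows, since $I_0=0$.
\end{proof}

From now on, we work on the almost sure event of Lemma \ref{lem:geometry} whenever we compare two directions.

\section{The proof of Theorem \ref{thm:shape}}
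\label{sec:shape}

\subsection{Convergence of the derivative martingale}

We say that a time $t\geq1$ is \textit{calm} for $\theta$ if
\[
  W_t(\theta)<t^{-1/9}\big(1+Z_t(\theta)\big).
\]
By \eqref{eqn:transfer}, if $t\leq3T$ is calm for $\theta$, $\norm{\theta-\theta'}\leq T^{-2}$ and $\ell\in[0,\log T]$, then
\begin{equation}
  \label{eqn:calmTransfer}
  1+D^\ell_t(\theta')=\big(1+O(t^{-1/9}\log T)\big)\big(1+Z_t(\theta)\big).
\end{equation}

\begin{lemma}
\label{lem:calm}
There exist $k,C>0$ such that a.s., for all large integers $T$ and all $\theta\in\Sd$,
\begin{enumerate}
  \item the times of $[T,2T]$ that are not calm for $\theta$ are covered by $k$ intervals of length $T^{9/10}$;
  \item if $T\leq s\leq t$ and $s,t$ are calm for $\theta$, then $1+Z_t(\theta)\geq(1-Cs^{-1/10})(1+Z_s(\theta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\ell=\log T$, $h=d\log(3T)$ and $s_i=T+iT^{9/10}$. We first work in a fixed direction $\theta'$. We call an integer $0\leq i<T^{1/10}$ a failure if
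\[
  \Big(H_{s_{i+1}}\leq h\ \text{ and }\ W_{s_{i+1}}>T^{-1/4}(W_{s_i}+D^\ell_{s_i})\Big)\quad\text{or}\quad\sup_{t\in[s_i,s_{i+1}]}W_t>T^{1/8}W_{s_i}.
\]
This event belongs to $\calF_{s_{i+1}}$. As $D^{-h}\leq D^\ell+(h+\ell)W$, by \eqref{eqn:ballot} and \eqref{eqn:doob} its probability given $\calF_{s_i}$ is at most $CT^{-1/5}\log T+T^{-1/8}\leq CT^{-1/8}$. The probability of observing at least $80d$ failures is thus at most $(CT^{1/10-1/8})^{80d}\leq CT^{-2d}$. We also apply Lemma \ref{lem:concentration}(iii) with $2\delta=T^{-1/4}$. By the Borel--Cantelli lemma, a.s.\ for all large $T$ and all $\theta'\in\calU(T^{-2})$, there are fewer than $80d$ failures and
\begin{equation}
  \label{eqn:monotone}
  1+D^\ell_t(\theta')\geq(1-T^{-1/4})\big(1+D^\ell_s(\theta')\big)\quad\text{for all }s\leq t.
\end{equation}

Let $\theta\in\Sd$, $\theta'=\pi_{T^{-2}}(\theta)$ and $\rho_i=W_{s_i}(\theta')/(1+D^\ell_{s_i}(\theta'))$. By Lemma \ref{lem:geometry}(i), $\rho_i\leq(3T)^d$ and $H_{3T}(\theta')\leq h$. If $i$ is not a failure, \eqref{eqn:monotone} gives
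\[
  \rho_{i+1}\leq2T^{-1/4}(\rho_i+1).
\]
Suppose that $i\geq4d+2$ and that none of $i-4d-2,\ldots,i$ is a failure. This excludes at most $k=(80d+1)(4d+3)$ values of $i$. Iterating the last inequality, we have $\rho_i\leq3T^{-1/4}$. Using \eqref{eqn:monotone} again, for any $t\in[s_i,s_{i+1}]$,
\[
  W_t(\theta)\leq2W_t(\theta')\leq CT^{-1/8}\big(1+D^\ell_t(\theta')\big).
\]
Then \eqref{eqn:transfer} gives $1+D^\ell_t(\theta')\leq2(1+Z_t(\theta))$, so $t$ is calm for $\theta$. This proves (i).

Let $s\leq t\leq2s$ be large calm times for $\theta$. Applying \eqref{eqn:calmTransfer} and \eqref{eqn:monotone} with $\lfloor s\rfloor$ in place of $T$, we obtain $1+Z_t(\theta)\geq(1-s^{-1/10})(1+Z_s(\theta))$. If $t>2s$, by (i) we can find calm times $s=t_0<\cdots<t_n=t$ with $t_{j+1}\leq2t_j$ for all $j$, and $t_{j+1}\geq\frac32t_j$ for $j<n-1$. Multiplying the corresponding inequalities proves (ii).
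\end{proof}

\begin{lemma}
\label{lem:limit}
Almost surely, for every $\theta$, $Z_t(\theta)$ has a limit $Z(\theta)\in(0,+\infty]$ as $t\to+\infty$ along the calm times for $\theta$. The function $Z$ is lower semicontinuous.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calm}(ii), the lower limit along calm times is at least the upper limit, so $Z(\theta)$ exists. It is non-negative by \eqref{eqn:calmTransfer}. Let $s$ be a large calm time for $\theta$. As $W_s$ and $Z_s$ are continuous on $\Sd$, $s$ is calm for all $\theta'$ near $\theta$. Lemma \ref{lem:calm}(ii) then yields
\[
  \liminf_{\theta'\to\theta}\big(1+Z(\theta')\big)\geq(1-Cs^{-1/10})\big(1+Z_s(\theta)\big).
\]
Letting $s\to+\infty$ shows that $Z$ is lower semicontinuous.

It remains to prove that $Z$ does not vanish. For an integer $n$ and $u\in\calN_n$, we mark with a superscript $u$ the quantities associated with the BBM issued from $u$ at time $n$, seen from $X_n(u)$. We have $Z_{n+t}=\sum_{u\in\calN_n}e^{-V_n(u)}(Z^u_t+V_n(u)W^u_t)$. Calm times have density one, so we can let $t\to+\infty$ with $n+t$ calm for the whole process and $t$ calm for each subtree. We obtain
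\[
  Z(\theta)=\sum_{u\in\calN_n}e^{-V^\theta_n(u)}Z^u(\theta)\quad\text{for all }\theta\in\Sd.
\]
For a fixed $\theta_0$ we have $Z(\theta_0)>0$ a.s.\ by \cite{LaS87}. By lower semicontinuity, there is a deterministic neighbourhood $O$ of $\theta_0$ such that $\P(Z>0\text{ on }O)\geq1/2$. By the last display, the probability that $Z$ vanishes somewhere in $O$ is at most $\E(2^{-\#\calN_n})$ for all $n$, hence is zero. We conclude by compactness of the sphere.
\end{proof}

\subsection{The ergodic theorem}

In this subsection, we fix $x\in\R$ and write $c=c_*e^{-\sqrt2x}$. For an integer $T$, we set
\[
  r=T^{49/50}\quad\text{and}\quad\ell=\tfrac1{10}\log T.
\]
Recall \eqref{eqn:defHarmonic}. In a given direction, for an integer $n\in[T,2T]$ and $s'\leq s\leq n-r$, let
\[
  \Psi^n_{s',s}=\sum_{u\in\calN^\ell_{s',s}}f_n(s,V_s(u)-\ell)e^{-V_s(u)}\quad\text{and}\quad\Psi^n_s=\Psi^n_{s,s}.
\]
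For $t\in[T,2T]$, the branching property gives
\[
  P_t:=\P\left(M_t\leq m_t+x\mid\calF_{t-r}\right)=\prod_{u\in\calN_{t-r}}(1-q_u),
\]
where $q_u$ is the value of $\P(I_r<\frac32\log r-y)$ at $y=y_u:=V_{t-r}(u)+\sqrt2x-\frac32\log(t/r)$.

\begin{lemma}
\label{lem:conditional}
There is a deterministic sequence $\epsilon_T\to0$ such that for all large $T$ and $t\in[T,2T]$,
\[
  (c-\epsilon_T)\Psi^{\lceil t\rceil}_{t-r}-e^{-T^{1/4}}W_{t-r}\leq\sum_{u\in\calN_{t-r}}q_u\leq(c+\epsilon_T)\Psi^{\lceil t\rceil}_{t-r}+T^{1/25}W_{t-r}.
\]
Moreover, $\max_uq_u\leq\epsilon_T$ on the event $\{I_{t-r}>\ell\}$.
\end{lemma}

\begin{proof}
Let $u\in\calN_{t-r}$, $V=V_{t-r}(u)$ and $z=(V-\ell)_+$. We compare $q_ue^V$ with $f=f_{\lceil t\rceil}(t-r,z)$, using that $e^{V-y_u}=e^{-\sqrt2x}(t/r)^{3/2}\leq CT^{3/100}$.

If $V\leq\ell$, then $f=0$, and $q_ue^V\leq CT^{3/100}\log T$ by \eqref{eqn:tailBound}. If $V>\ell$, then $\frac1{20}\log T\leq y_u-z\leq\log T$, so the last claim follows from \eqref{eqn:tailBound}. If moreover $y_u>r^{2/3}$, then $cf\leq e^{-T^{1/4}}$, and $q_ue^V\leq1$ by \eqref{eqn:tailBound}. In the remaining case, \eqref{eqn:tailSharp} gives
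\[
  q_ue^V=(c+o(1))(t/r)^{3/2}y_ue^{-z^2/(4r)},\quad\text{while}\quad f=(1+o(1))(t/r)^{3/2}ze^{-z^2/(4r)},
\]
both uniformly. As $z\leq y_u\leq z+\log T$, we conclude by multiplying by $e^{-V}$ and summing over $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
By Lemmas \ref{lem:calm} and \ref{lem:limit}, only (ii) is left to prove. We start with two estimates that hold on the whole of $\calU(T^{-2})$.

In a fixed direction, let $\Delta_t=\ind{M_t\leq m_t+x}-P_t$ for $t\in[T,2T]$, and $\Delta_t=0$ for $t>2T$. For any $v\in[0,r)$, $\sum_{j\geq 0}\Delta_{T+v+jr}$ is a sum of at most $2T/r$ martingale increments bounded by $1$. We apply Hoeffding's lemma, then Jensen's inequality in $v$, and obtain $\E\exp(\frac\beta r\int_T^{2T}\Delta_t\,dt)\leq e^{\beta^2T/r}$ for all $\beta\in\R$. Thus, except with probability $2\exp(-T^{1/50}/(4\log^2T))$,
\begin{equation}
  \label{eqn:lln}
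  \Big|\frac1T\int_T^{2T}\big(\ind{M_t\leq m_t+x}-P_t\big)dt\Big|\leq\frac1{\log T}.
\end{equation}
Next, $f_n(s,z)\leq3T^{3/100}z$ for $n\leq 2T$ and $s\leq n-r$. We apply Lemma \ref{lem:concentration}(ii) with $\delta=T^{-1/25}$. Except with probability $CT^2\exp(-T^{1/50}/C)$, for all integers $n\in[T,2T]$ and $s'\geq0$, and all $s\in[s',n-r]$,
\begin{equation}
  \label{eqn:stable}
  |D^\ell_{s',s}-D^\ell_{s'}|+|\Psi^n_{s',s}-\Psi^n_{s'}|\leq4T^{-1/100}(1+D^\ell_{s'}).
\end{equation}
By the Borel--Cantelli lemma, a.s., for each rational $x$, \eqref{eqn:lln} and \eqref{eqn:stable} hold for all large $T$ in all the directions of $\calU(T^{-2})$. The rest of the proof is deterministic.

Let $\theta\in\Sd$ and $x$ be rational. From now on, $P$, $W$, $D$ and $\Psi$ are taken in the direction $\theta'=\pi_{T^{-2}}(\theta)$. By \eqref{eqn:calmTransfer},
\begin{equation}
  \label{eqn:calmLimit}
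  D^\ell_s\longrightarrow Z(\theta)\quad\text{as }T\to+\infty,\text{ uniformly over the calm times }s\in[T^{1/3},2T]\text{ of }\theta.
\end{equation}
By Lemma \ref{lem:calm}(i), we can choose a calm integer $s_0\in[T^{1/3},3T^{1/3}]$. Every $u\in\calN_{s_0}$ satisfies $V_{s_0}(u)\leq5s_0=o(T^{1/2})$, so $\Psi^n_{s_0}=(1+o(1))D^\ell_{s_0}$. With \eqref{eqn:stable} and \eqref{eqn:calmLimit}, we obtain, uniformly in $n\in[T,2T]$ and $s\in[s_0,n-r]$,
\begin{equation}
  \label{eqn:killedLimit}
  D^\ell_{s_0,s}\longrightarrow Z(\theta)\quad\text{and}\quad\Psi^n_{s_0,s}\longrightarrow Z(\theta).
\end{equation}
We have $\Psi^n_s\geq\Psi^n_{s_0,s}$, $W_{t-r}\leq(2T)^d$ and $P_t\leq\exp(-\sum_uq_u)$. Therefore Lemma \ref{lem:conditional} yields
\begin{equation}
  \label{eqn:ergodicUpper}
  \limsup_{T\to+\infty}\sup_{t\in[T,2T]}P_t\leq e^{-cZ(\theta)}.
\end{equation}

Assume now that $Z(\theta)<+\infty$, and let $\epsilon\in(0,1/2)$. Let $G$ be the set of $t\in[(1+2\epsilon)T,2T]$ such that all the times of $[t-2\epsilon T,t]$ are calm for $\theta$. By Lemma \ref{lem:calm}(i), for large $T$ the set $[T,2T]\setminus G$ has measure at most $3(k+1)\epsilon T$. Let $t\in G$, $n=\lceil t\rceil$, and choose an integer $s_1\in[t-2\epsilon T,t-\epsilon T]$. On $[s_1,t]$ we have $W=O(T^{-1/9})<e^{-\ell}$, so no individual is at or below the level $\ell$ during this interval. By \eqref{eqn:stable},
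\[
  \Psi^n_{t-r}=\Psi^n_{s_1,t-r}=\Psi^n_{s_1}+o(1).
\]
Moreover $f_n(s_1,z)\leq(2/\epsilon)^{3/2}z$, so by \eqref{eqn:calmLimit} and \eqref{eqn:killedLimit},
\[
  0\leq\Psi^n_{s_1}-\Psi^n_{s_0,s_1}\leq(2/\epsilon)^{3/2}\big(D^\ell_{s_1}-D^\ell_{s_0,s_1}\big)=o(1).
\]
Hence $\Psi^n_{t-r}\to Z(\theta)$. By Lemma \ref{lem:conditional}, $P_t\to e^{-cZ(\theta)}$ uniformly in $t\in G$.

We let $\epsilon\to0$ if $Z(\theta)$ is finite, and use \eqref{eqn:ergodicUpper} otherwise. In both cases, \eqref{eqn:lln} gives
\[
  \lim_{T\to+\infty}\frac1T\int_T^{2T}\ind{M_t(\theta')\leq m_t+x}\,dt=\exp\left(-c_*Z(\theta)e^{-\sqrt2x}\right).
\]
The right-hand side is continuous in $x$, and $|M_t(\theta)-M_t(\theta')|\leq9/T$. By monotonicity, the same limit holds for $\theta$ and all real $x$. As the integrand is bounded, $T$ need not be an integer. Splitting $[0,T]$ into the intervals $[2^{-j-1}T,2^{-j}T]$ gives \eqref{eqn:ergodic}.
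\end{proof}

\section{The upper bound of Theorem \ref{thm:spectrum}}
\label{sec:upper}

We say that a subset of $\Sd$ is \textit{$g$-small} if $g\leq d-1$ and its dimension is at most $d-1-g$, or if it is empty. A countable union of $g$-small sets is $g$-small, and so is a set that is $g'$-small for all $g'<g$. The main result of this section is the following.

\begin{lemma}
\label{lem:upper}
Almost surely, for every $g\geq0$, the set $\{\theta:\gamma(a(\theta),b(\theta))\geq g\}$ is $g$-small.
\end{lemma}

We use the usual covering argument. For $T$ a power of $2$, let $G_T$ be a random subset of $\calU(T^{-1/2})$ such that $\P(\theta'\in G_T)\leq T^{-g/2+o(1)}$ uniformly in $\theta'$. For any $s>d-1-g$, the sum $\sum_TT^{-s/2}\#G_T$ has finite mean. Therefore, almost surely,
\begin{equation}
  \label{eqn:covering}
  \{\theta:\pi_{T^{-1/2}}(\theta)\in G_T\text{ for infinitely many }T\}\quad\text{is }g\text{-small},
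\end{equation}
and if $g>d-1$ then $G_T$ is empty for all large $T$.

We first show that no direction is slower than a typical one. Given $\epsilon>0$, by \eqref{eqn:hushi} we can choose $K$ such that in a fixed direction
\begin{equation}
  \label{eqn:good}
  \P\left(I_t\leq K+(\tfrac32+\epsilon)\log(1+t)\text{ for all }t\geq0\right)\geq\tfrac12.
\end{equation}

\begin{lemma}
\label{lem:slow}
Almost surely, $a(\theta)\geq0$ and $b(\theta)\geq-1$ for every $\theta$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$ and $T=2^j$. In a fixed direction, let $E$ be the event in \eqref{eqn:good}, and $E_j$ the event that $I_t\leq(\frac12+\epsilon)\log t$ for some $t\in[T,2T]$. By \eqref{eqn:hushi}, infinitely many $E_j$ occur a.s. Hence $\P(E_j)\geq j^{-2}$ for all $j$ in some infinite deterministic set $J$.

Let $s=\sqrt j$. As $e^{-t}\#\calN_t$ has an a.s.\ positive limit, $\#\calN_s\geq j^4$ for large $j$. On the event $\{\#\calN_s\geq j^4\}$, the conditional probability that none of the subtrees issued at time $s$ satisfies $E$ is at most $e^{-j^2}$. The same holds for $E_j$ if $j\in J$. This bound remains summable after a union bound over $\calU(T^{-2})$. Moreover $V^\theta_s(u)\leq5s$ for all $u$ and $\theta$ when $j$ is large. By Lemma \ref{lem:geometry}(ii), a.s.\ for all large $j$ and all $\theta$, we have $I_t(\theta)\leq(\frac32+\epsilon)\log t+C\sqrt j$ for every $t\in[T,2T]$. If $j\in J$, we also have $I_t(\theta)\leq(\frac12+\epsilon)\log t+C\sqrt j$ for some $t\in[T,3T]$. We conclude by letting $\epsilon\to0$.
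\end{proof}

\begin{lemma}
\label{lem:limsup}
For any $b\geq-1$, the set $\{\theta:b(\theta)>b\}$ is a.s.\ $(b+1)$-small. Moreover,
\begin{equation}
  \label{eqn:envelope}
  \limsup_{t\to+\infty}\sup_{\theta\in\Sd}\frac{2H_t(\theta)}{\log t}\leq d-2\quad\text{a.s.}
\end{equation}
\end{lemma}

\begin{proof}
Let $G_T$ be the set of $\theta'\in\calU(T^{-1/2})$ such that $H_T(\theta')\leq d\log T$ and $I_t(\theta')\leq-\frac b2\log T$ for some $t\in[T/2,T]$. By \eqref{eqn:doob} and \eqref{eqn:ballot},
\[
  \P(\theta'\in G_T)\leq T^{-b/2}\E\left[W_{T/2}\ind{H_{T/2}\leq d\log T}\right]\leq CT^{-(b+1)/2}\log T.
\]
Let $\epsilon>0$. By Lemma \ref{lem:geometry}, for large $T$, if $\lambda_t(\theta)\geq b+\epsilon$ for some $t\in[T/2,T]$ then $\pi_{T^{-1/2}}(\theta)\in G_T$. The first claim follows from \eqref{eqn:covering}. If $b>d-2$, then $G_T$ is eventually empty, which gives \eqref{eqn:envelope}.
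\end{proof}

A much finer form of \eqref{eqn:envelope} is proved in \cite{GMR26}. We now show that a permanent lead cannot be produced by many small fluctuations: it requires a record of the same height.

\begin{lemma}
\label{lem:needRecord}
Almost surely, for every $\theta$, $\displaystyle a(\theta)\leq\liminf_{t\to+\infty}\frac{2H_t(\theta)}{\log t}$.
\end{lemma}

\begin{proof}
Let $\alpha,\epsilon>0$ be rational, and $k\geq6d/\epsilon$ be an integer. For an integer $T$, set $h=\frac\alpha2\log T+1$ and $t_i=T(1+i/k)$. In a fixed direction, for $0\leq i<k$, let
\[
  E_i=\Big\{H_{t_i}\leq h,\ D^{-h-1}_{t_i}\leq e^h\log^2T,\ I_{t_{i+1}}<\tfrac{3-\alpha-\epsilon}2\log T+1\Big\}.
\]
We apply \eqref{eqn:tailBound} with $r=T/k$ to the descendants of each $u\in\calN_{t_i}$, the corresponding value of $y$ being $V_{t_i}(u)+\frac{\alpha+\epsilon}2\log T-\frac32\log k-1$. Using \eqref{eqn:domination}, for large $T$,
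\[
  \P(E_i\mid\calF_{t_i})\leq CT^{-(\alpha+\epsilon)/2}e^h\log^3T\leq T^{-\epsilon/3}.
\]
Thus $\P(\bigcap_iE_i)\leq T^{-2d}$, and Lemma \ref{lem:concentration}(i) gives
\[
  \P\Big(H_{2T}\leq h,\ \max_{t\in[T,2T]}I_t<\tfrac{3-\alpha-\epsilon}2\log T+1\Big)\leq T^{-2d}+2e^{-(\log T)^2/150}.
\]
We take a union bound over $\calU(T^{-2})$ and use Lemma \ref{lem:geometry}(ii). Almost surely, for all large $T$ and all $\theta$,
\[
  \max_{t\in[T,2T]}I_t(\theta)<\tfrac{3-\alpha-\epsilon}2\log T\quad\Longrightarrow\quad H_{2T}(\theta)>\tfrac\alpha2\log T.
\]
If $a(\theta)>\alpha+\epsilon$, the condition on the left holds for all large $T$, so $\liminf2H_t(\theta)/\log t\geq\alpha$. As $H\geq0$, this ends the proof.
\end{proof}

The next lemma bounds the cost of a sequence of records.

\begin{lemma}
\label{lem:records}
Let $0<a<b$ and $0<b_0<b$. Almost surely, the set of $\theta$ such that
\begin{equation}
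  \label{eqn:records}
  \liminf_{t\to+\infty}\frac{2H_t(\theta)}{\log t}>a\quad\text{and}\quad b_0<\limsup_{t\to+\infty}\frac{2H_t(\theta)}{\log t}<b
\end{equation}
is $\frac{b_0}b\gamma(a,b)$-small.
\end{lemma}

\begin{proof}
Fix $k\geq1$. For $T$ a power of $2$ and $0\leq j\leq k$, set
\[
  h_j=\frac{b_0}2\Big(\frac ab\Big)^j\log T,\qquad t_j=e^{2h_j/b},\qquad t_{-1}=2T.
\]
Observe that $t_j\leq T$ and $h_j=\frac b2\log t_j$ for $j\geq0$, and that $h_j=\frac a2\log t_{j-1}$ for $j\geq1$. Let $G_T$ be the set of directions of $\calU(T^{-1/2})$ in which all the events
\[
  E_j=\{t_j\leq\tau_{h_j}\leq t_{j-1}/2\},\qquad0\leq j\leq k,
\]
occur. If $\theta$ satisfies \eqref{eqn:records}, there are $\epsilon>0$ and infinitely many $T$ such that for all $0\leq j\leq k$,
\[
  H_{t_j}(\theta)\leq h_j-\epsilon\log T\quad\text{and}\quad H_{t_{j-1}/2}(\theta)\geq h_j+\epsilon\log T.
\]
Indeed, the second inequality for $j=0$ holds infinitely often, and all the others hold for every large $T$. By Lemma \ref{lem:geometry}(iii), $\pi_{T^{-1/2}}(\theta)\in G_T$ for infinitely many $T$.

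We now bound $\P(\theta'\in G_T)$. Let $E'_j$ be the event that $E_j$ occurs and that $D^{-h_j-1}\leq e^{h_j}\log^2T$ at time $\tau_{h_j}$. By Lemma \ref{lem:concentration}(i), $\P(E_j\setminus E'_j)\leq2e^{-(\log T)^2/150}$. By \eqref{eqn:doob} and \eqref{eqn:ballot}, $\P(E_k)\leq h_ke^{-h_k}t_k^{-1/2}$. Let $j<k$ and $s=\tau_{h_{j+1}}$. On $E'_{j+1}$ we have $s\leq t_j/2$, so $E_j$ implies $s+t_j/2\leq\tau_{h_j}<+\infty$. By \eqref{eqn:doob}, \eqref{eqn:ballot} and \eqref{eqn:domination}, on $E'_{j+1}$,
\[
  \P(E_j\mid\calF_s)\leq e^{-h_j}(t_j/2)^{-1/2}D^{-h_j}_s\leq Ce^{h_{j+1}-h_j}t_j^{-1/2}\log^3T.
\]
The events $E'_{j+1},\ldots,E'_k$ belong to $\calF_s$, so these bounds can be multiplied. We obtain
\[
  \P(\theta'\in G_T)\leq T^{o(1)}e^{-h_0}\prod_{j=0}^kt_j^{-1/2}=T^{-g_k/2+o(1)},\quad\text{where}\quad g_k=\frac{b_0}b\Big(b+\sum_{j=0}^k\Big(\frac ab\Big)^j\Big).
\]
We conclude by \eqref{eqn:covering}, as $g_k\to\frac{b_0}b\gamma(a,b)$ when $k\to+\infty$.
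\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
We work on the event where the four previous lemmas hold for all rational parameters. Let $g'<g$, and let $\theta$ satisfy $\gamma(a(\theta),b(\theta))\geq g$. By Lemmas \ref{lem:slow} and \ref{lem:limsup}, $a(\theta)\geq0$ and $-1\leq b(\theta)\leq d-2$.

If $a(\theta)=0$ then $b(\theta)\geq g-1$. These directions form a $g$-small set by Lemma \ref{lem:limsup}.

Suppose that $a(\theta)>0$. As $\limsup2H_t(\theta)/\log t=b(\theta)_+$, Lemma \ref{lem:needRecord} shows that $a(\theta)\leq b(\theta)$, and that \eqref{eqn:records} holds whenever $0<a<a(\theta)$ and $0<b_0<b(\theta)<b$. When $a\to a(\theta)$ and $b_0,b\to b(\theta)$, the quantity $\frac{b_0}b\gamma(a,b)$ tends to $\gamma(a(\theta),b(\theta))$. This includes the case $a(\theta)=b(\theta)$, where the limit is infinite. Thus $\theta$ belongs to one of the countably many sets of Lemma \ref{lem:records} with rational parameters such that $\frac{b_0}b\gamma(a,b)>g'$. Their union is $g'$-small, and we let $g'\to g$.
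\end{proof}

\section{The lower bound of Theorem \ref{thm:spectrum}}
\label{sec:lower}

We fix $(a,b)$ such that $\gamma=\gamma(a,b)\in(0,d-1]$. We construct a random measure on the directions in which one line of descent sets a prescribed sequence of records.

\subsection{The path of the spine}

Let $n_1\geq 1$ be a large constant. For $k\geq1$, we set $n_k=n_1(b/a)^{k-1}$ if $a>0$, and $n_k=n_1k!$ if $a=0$. Let $\Sigma_0=h_0=0$ and
\[
  L_k=e^{n_k},\qquad\Sigma_k=n_1+\cdots+n_k,\qquad h_k=\gamma n_k-\Sigma_k-\sqrt{n_k}.
\]
We have $\Sigma_k+|h_k|\leq Cn_k$, with $C$ independent of $n_1$. By the definition of $\gamma$,
\begin{equation}
  \label{eqn:heights}
  \lim_{k\to+\infty}h_k/n_k=b.
\end{equation}
We choose $n_1$ large enough that $0<L_k-1-h_{k-1}+h_k\leq2L_k$ for all $k\geq 1$.

Given the path $S$, we define $A_0=T_0=0$ and
\[
  A_k=\inf\{t\geq T_{k-1}:S_t+h_{k-1}+1=L_k\},\qquad T_k=\inf\{t\geq A_k:S_t=-h_k\}.
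\]
We call $[T_{k-1},A_k]$ the $k$th ascent and $[A_k,T_k]$ the $k$th descent. Let
\[
  \xi_t=\begin{cases}e^{\Sigma_{k-1}}(S_t+h_{k-1}+1)&\text{during the $k$th ascent,}\\ e^{\Sigma_k}&\text{during the $k$th descent,}\end{cases}
\]
until this quantity first vanishes, and $\xi_t=0$ afterwards. Then $\xi$ is a continuous non-negative local martingale with $\xi_0=1$. We also set $g_t=\xi_te^{-S_t}$ and $S^*_t=\max_{s\leq t}|S_s|$.

For $t\in[A_k,A_{k+1}]$, we write $z_t=S_t+h_k+1$. As long as $\xi_t>0$, we have $z_t>0$ and $\xi_t\leq e^{\Sigma_k}z_t$. Moreover $L_k\leq1+2S^*_t$ if $k\geq1$. Consequently
\begin{equation}
  \label{eqn:polynomial}
  \xi_t+g_t\leq C(1+S^*_t)^C\quad\text{for all }t\geq0.
\end{equation}
In particular $\xi$ is a martingale. Let $\Q$ be the law on paths that has density $\xi_t$ on $[0,t]$ for every $t$. Under $\Q$, the successive ascents and descents are independent. During the $k$th ascent, $z$ is a three-dimensional Bessel process run at speed $2$ from $1$ to $L_k$. During the descents, $S$ keeps its Brownian dynamics.

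The Green function of $S$ killed at $0$ is $x\wedge y$. Hence, under $\Q$, the mean occupation density of $z$ at $y>0$ is at most $y$ during a descent, and at most $(1\wedge y)y$ during an ascent. It follows that for all $k\geq0$,
\begin{equation}
  \label{eqn:green}
  \E_\Q\Big[\int_{A_k}^{A_{k+1}}e^{-S_t}dt\Big]\leq Ce^{h_k}\quad\text{and}\quad\E_\Q\Big[\int_{A_k}^{A_{k+1}}g_t\,dt\Bigm|A_k\Big]\leq Ce^{\Sigma_k+h_k}.
\end{equation}
The maximum of a Bessel process has Gaussian tails, the $k$th ascent has mean duration at most $L_k^2$, and the duration of a descent is controlled by the reflection principle. Therefore
\begin{equation}
  \label{eqn:durations}
  \Q\left(A_k-T_{k-1}\leq L_k^2/n_k^2\right)\leq Ce^{-n_k^2/C}\quad\text{and}\quad\Q\left(T_k-T_{k-1}\geq L_k^2n_k^2\right)\leq C/n_k.
\end{equation}
As $(n_k)$ grows at least geometrically, the Borel--Cantelli lemma gives
\begin{equation}
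  \label{eqn:dates}
  \log A_k\sim\log T_k\sim2n_k\quad\Q\text{-a.s.}
\end{equation}

The \textit{process with spine} is the following branching process on $\R$. A distinguished individual follows a path $S$ with law $\Q$. At rate $2$, it gives birth at its current position to independent copies of the one-dimensional process $V$. We define $I_t$, $H_t$ and $\lambda_t=-2I_t/\log t$ for this process as before.

\begin{lemma}
\label{lem:spine}
Almost surely, the process with spine satisfies
\begin{equation}
  \label{eqn:spineOne}
  \limsup_{t\to+\infty}\lambda_t\geq b
\end{equation}
and, if $a>0$,
\begin{equation}
  \label{eqn:spineTwo}
  \liminf_{t\to+\infty}\lambda_t\geq a-3,\qquad\liminf_{t\to+\infty}\frac{2H_t}{\log t}\leq a,\qquad\limsup_{t\to+\infty}\frac{2H_t}{\log t}\leq b.
\end{equation}
\end{lemma}

\begin{proof}
As $I_{T_k}\leq-h_k$, \eqref{eqn:spineOne} follows from \eqref{eqn:heights} and \eqref{eqn:dates}. Assume that $a>0$. Then $(h_k)$ is eventually increasing, tends to $+\infty$, and $h_k/n_{k+1}\to a$.

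For large $k$, the spine stays above $-h_k-1$ until time $A_{k+1}$. By \eqref{eqn:doob} and \eqref{eqn:green}, the probability that a subtree born before $A_{k+1}$ ever reaches $-h_k-\sqrt{n_k}$ is at most
\[
  2e^{-h_k-\sqrt{n_k}}\E_\Q\Big[\int_0^{A_{k+1}}e^{-S_t}dt\Big]\leq Cke^{-\sqrt{n_k}},
\]
which is summable. Thus a.s.\ $H_{A_{k+1}}\leq h_k+\sqrt{n_k}$ for large $k$. With \eqref{eqn:dates}, taking $t=A_{k+1}$ gives the second inequality in \eqref{eqn:spineTwo}, and taking any $t\in[A_k,A_{k+1}]$ gives the third one.

Let $\epsilon>0$. Given $S$, the number of subtrees born during $[T_k,T_k+k]$ that satisfy the event in \eqref{eqn:good}, relative to their time and place of birth, is Poisson with mean at least $k$. So a.s.\ there is such a subtree for all large $k$. By \eqref{eqn:dates} and the Gaussian tails of the Bessel process, a.s.\ for large $k$ this time interval lies in the $(k+1)$th ascent and $S\leq-h_k+k$ on it. Hence
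\[
  I_t\leq-h_k+k+K+(\tfrac32+\epsilon)\log(1+t)\quad\text{for all }t\geq T_k+k.
\]
We use this bound for $t\leq T_{k+1}+k+1$, in which case $\log t\leq(2+o(1))n_{k+1}$. We obtain $\liminf\lambda_t\geq a-3-2\epsilon$, and let $\epsilon\to0$.
\end{proof}

\subsection{A measure on the exceptional directions}

We regard $\xi_t$ and $g_t$ as functionals of a path, and set
\[
  w_t(\theta)=\sum_{u\in\calN_t}g_t\big(V^\theta(u)\big)\quad\text{and}\quad\mu_t(d\theta)=w_t(\theta)\sigma(d\theta).
\]
By \eqref{eqn:manytoone}, $w(\theta)$ is a non-negative martingale with mean $1$. For a measure $\nu$ on $\Sd$, we write
\[
  \mathcal E(\nu)=\iint\norm{\theta-\theta'}^{-(d-1-\gamma)}\nu(d\theta)\nu(d\theta').
\]

\begin{lemma}
\label{lem:measure}
Almost surely, $\mu_t$ converges weakly to a measure $\mu$ such that $\mathcal E(\mu)<+\infty$. We have $\E(\mu)=\sigma$. Moreover, a.s., for $\mu$-almost every $\theta$, the process $V^\theta$ satisfies the conclusions of Lemma \ref{lem:spine}.
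\end{lemma}

\begin{proof}
The convergence holds because $\mu_t(f)$ is a non-negative martingale for each $f$ in a countable dense set of non-negative continuous functions. Let $\theta,\theta'\in\Sd$, and let $B$ be a $d$-dimensional Brownian motion. We denote by $\xi_s,g_s$ and $\xi'_s,g'_s$ the functionals of the paths $2s-\sqrt2B_s\cdot\theta$ and $2s-\sqrt2B_s\cdot\theta'$, and set $G_{\theta,\theta'}(s)=e^s\E(g_sg'_s)$. As $(e^sg_s)$ and $(e^sg'_s)$ are martingales, \eqref{eqn:manytotwo} gives
\begin{equation}
  \label{eqn:secondMoment}
  \E\left[w_t(\theta)w_t(\theta')\right]=G_{\theta,\theta'}(t)+2\int_0^tG_{\theta,\theta'}(s)\,ds.
\end{equation}

We bound $G_{\theta,\theta'}$ in two ways. First, by the Cauchy--Schwarz inequality and \eqref{eqn:manytoone},
\[
  G_{\theta,\theta'}(s)\leq G_{\theta,\theta}(s)=\E_\Q\left[g_s(S)\right].
\]
Second, let $v=(\theta+\theta')/\sqrt2$, so that $\norm v^2/2=1-\norm{\theta-\theta'}^2/4$. We have
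\[
  G_{\theta,\theta'}(s)=e^{-s\norm{\theta-\theta'}^2/4}\E\left[(\xi_sg_s\xi'_sg'_s)^{1/2}e^{v\cdot B_s-s\norm v^2/2}\right]\leq C(1+s)^Ce^{-s\norm{\theta-\theta'}^2/4},
\]
by \eqref{eqn:polynomial} and the Girsanov theorem, the drift $v$ being bounded.

Let $J(s)=\iint\norm{\theta-\theta'}^{-(d-1-\gamma)}G_{\theta,\theta'}(s)\sigma(d\theta)\sigma(d\theta')$ and $\delta(s)=(s+e^2)^{-1/2}\log(s+e^2)$. We use the first bound when $\norm{\theta-\theta'}\leq\delta(s)$ and the second one otherwise. As $\gamma>0$, this yields
\[
  J(s)\leq C\delta(s)^\gamma\E_\Q\left[g_s(S)\right]+C(1+s)^{-2}.
\]
The function $\delta$ is decreasing, and $\E_\Q[\delta(A_k)^\gamma]\leq CL_k^{-\gamma}n_k^{2\gamma}$ by \eqref{eqn:durations}. As $e^{\Sigma_k+h_k}=L_k^\gamma e^{-\sqrt{n_k}}$, we deduce from \eqref{eqn:green} that
\[
  \int_0^{+\infty}J(s)\,ds\leq C+C\sum_{k\geq1}e^{\Sigma_k+h_k}\E_\Q\left[\delta(A_k)^\gamma\right]\leq C+C\sum_{k\geq1}n_k^{2\gamma}e^{-\sqrt{n_k}}<+\infty.
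\]
In particular $J\leq1$ along some sequence of times tending to infinity. By \eqref{eqn:secondMoment}, $\E[\mathcal E(\mu_t)]$ is bounded along this sequence. The lower semicontinuity of $\mathcal E$ and Fatou's lemma give $\E[\mathcal E(\mu)]<+\infty$. As $\mu_t(\Sd)^2\leq C\mathcal E(\mu_t)$, the martingale $\mu_t(f)$ is bounded in $L^2$ for every continuous $f$. Hence $\E[\mu(f)\mid\calF_t]=\mu_t(f)$, and in particular $\E(\mu)=\sigma$.

Consider the probability measure $\P(d\omega)\mu(\omega,d\theta)$. By the last identity and a monotone class argument, it agrees with $w_t(\theta)\P(d\omega)\sigma(d\theta)$ on the events that depend only on $\theta$ and on the BBM up to time $t$. Under this measure, for every $t$, the law of $V^\theta$ up to time $t$ is therefore that of the one-dimensional process $V$ biased by $w_t$. By the spinal decomposition \cite{ChR88,HaR17}, the process biased by $w$ is the process with spine. The last claim now follows from Lemma \ref{lem:spine}.
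\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
The first assertion and the upper bound on the dimension are contained in Lemma \ref{lem:upper}. If $\gamma(a,b)=0$ then $(a,b)=(0,-1)$, and the set under study has full measure in $O$ by \eqref{eqn:hushi} and Fubini's theorem. We assume from now on that $\gamma=\gamma(a,b)\in(0,d-1]$. It is enough to treat one set $O$ in a countable base of open sets.

For an integer $n$ and $u\in\calN_n$, let $\mu^u$ be the measure built from the BBM issued from $u$ at time $n$. Given $\calF_n$, these are independent copies of $\mu$, and $\P(\mu(O)>0)>0$. As $\#\calN_n\to+\infty$, a.s.\ there exist $n$ and $u\in\calN_n$ such that $\mu^u(O)>0$.

For any $n$ and $u\in\calN_n$, the subtrees issued from the other individuals of $\calN_n$ are conditionally independent of $\mu^u$. By \eqref{eqn:doob} and Fubini's theorem, their records remain bounded in $\mu^u$-almost every direction. In such a direction,
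\[
  H_{n+t}(\theta)=H^u_t(\theta)+O(1)\quad\text{and}\quad I_{n+t}(\theta)\leq I^u_t(\theta)+O(1).
\]
By Lemma \ref{lem:measure}, the whole process $V^\theta$ thus satisfies the conclusions of Lemma \ref{lem:spine} for $\mu^u$-almost every $\theta$.

If $a>0$, then \eqref{eqn:spineOne}, \eqref{eqn:spineTwo} and Lemma \ref{lem:needRecord} show that $a(\theta)=a$ and $b(\theta)=b$ for these $\theta$. Suppose that $a=0$. As $\mathcal E(\mu^u)<+\infty$, the measure $\mu^u$ gives no mass to a $g$-small set with $g>\gamma$. By Lemma \ref{lem:upper} and \eqref{eqn:spineOne}, $\mu^u$-almost every $\theta$ satisfies
\[
  \gamma(a(\theta),b(\theta))\leq b+1\leq b(\theta)+1.
\]
Since $\gamma(a',b')>b'+1$ when $a'\neq0$ and $b'$ is finite, this forces $a(\theta)=0$ and $b(\theta)=b$.

In both cases, $\{\theta\in O:a(\theta)=a,\ b(\theta)=b\}$ carries a non-zero measure with finite $(d-1-\gamma)$-energy. It is therefore non-empty, and its dimension is at least $d-1-\gamma$ by Frostman's criterion.
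\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lead}]
For $0<a<b$, we have
\[
  \gamma(a,b)=1+a+(b-a)+\frac a{b-a}\geq(1+\sqrt a)^2,
\]
with equality when $b=a+\sqrt a$. The dimension formula follows from Lemma \ref{lem:upper} and Theorem~\ref{thm:spectrum}. They also show that $\max_\theta a(\theta)=(\sqrt{d-1}-1)^2$ a.s., which is the second claim.
\end{proof}

\section{The proof of Theorem \ref{thm:singular}}
\label{sec:singular}

We first show that the derivative martingale can only diverge in directions where individuals come close to $\sqrt2t$, or pass it, infinitely often.

\begin{lemma}
\label{lem:finite}
Almost surely, for every $\theta$ such that $b(\theta)<0$, $Z_t(\theta)$ has a finite limit as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $\kappa>0$ be rational, $T$ be a power of $2$ and $\ell=\kappa\log T$. By Lemma \ref{lem:concentration}(ii) and the Borel--Cantelli lemma, a.s.\ for all large $T$, in all the directions of $\calU(T^{-2})$,
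\begin{equation}
  \label{eqn:twoLevels}
  |D^{\ell'}_{T,t}-D^{\ell'}_T|\leq T^{-\kappa/3}(1+D^{\ell'}_T)\quad\text{for }t\in[T,2T]\text{ and }\ell'\in\{\ell,2\ell\}.
\end{equation}
Let $b(\theta)<0$, and choose $\kappa$ such that $I_t(\theta)\geq3\kappa\log t$ for all large $t$. For large $T$, in the direction $\theta'=\pi_{T^{-2}}(\theta)$, all individuals stay above $2\ell$ during $[T,2T]$. Thus $D^{\ell'}_{T,t}=Z_t-\ell'W_t$ for both values of $\ell'$, and $Z_t=2D^\ell_{T,t}-D^{2\ell}_{T,t}$. Moreover $Z_t(\theta)=(1+O(1/T))Z_t(\theta')$ by Lemma \ref{lem:geometry}(ii), as all the $V_t(u)$ exceed $1$. By \eqref{eqn:twoLevels},
\[
  \sup_{t\in[T,2T]}|Z_t(\theta)-Z_T(\theta)|\leq C\big(T^{-\kappa/3}+T^{-1}\big)\big(1+Z_T(\theta)\big).
\]
These relative errors are summable over the powers of $2$, so $\log(1+Z_t(\theta))$ has a finite limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
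The set of directions in which $Z_t(\theta)$ has no finite limit contains $\{Z=+\infty\}$. By Lemma \ref{lem:finite} it is contained in $\{\theta:b(\theta)\geq0\}$, whose dimension is at most $d-2$ by Lemma \ref{lem:limsup}. For every $K$, the set $\{Z>K\}$ is open by Theorem \ref{thm:shape} and dense by \eqref{eqn:gmr}. By Baire's theorem, $\{Z=+\infty\}$ is a dense $G_\delta$. This proves (i) when $d=2$.

Let $d\geq3$. If $a(\theta)>0$ then $M_t(\theta)-m_t\to+\infty$, so $Z(\theta)=+\infty$ by Theorem \ref{thm:shape}(ii). By Theorem~\ref{thm:spectrum} applied to $(a,a+\sqrt a)$, the set $\{Z=+\infty\}$ has dimension at least $d-1-(1+\sqrt a)^2$ in every non-empty open set, for all small rational $a>0$. Letting $a\to0$ ends the proof of (i).

By \eqref{eqn:gmr}, to prove (ii) we only have to consider $p<\frac{d-1}{d-2}$. We choose $\kappa>\frac{d-2}2$ such that $p<1+\frac1{2\kappa}$, and set
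\[
  \Omega_n=\{H_t(\theta)\leq\kappa\log t\text{ for all }t\geq n\text{ and }\theta\in\Sd\}.
\]
By \eqref{eqn:envelope}, $\P(\Omega_n)\to1$. Fix $\theta$ and $h>\kappa\log n$. On $\Omega_n$ we have $\tau_h\geq e^{h/\kappa}$. We use \eqref{eqn:doob} and \eqref{eqn:ballot} when $\tau_h$ is finite, and Lemma \ref{lem:concentration}(i) with \eqref{eqn:domination} otherwise. We obtain
\begin{align*}
  \P\left(Z(\theta)>h^2e^h,\ \Omega_n\right)&\leq\P\big(e^{h/\kappa}\leq\tau_h<+\infty\big)+\P\Big(\tau_h=+\infty,\ \sup_{t\geq0}Z_t(\theta)>h^2e^h\Big)\\
  &\leq he^{-h(1+\frac1{2\kappa})}+2e^{-h^2/150}.
\end{align*}
Therefore $\E[Z(\theta)^p\mathbf 1_{\Omega_n}]$ is bounded uniformly in $\theta$. By Fubini's theorem, $\int Z^p\,d\sigma$ is a.s.\ finite on $\Omega_n$, and we let $n\to+\infty$.
\end{proof}

\end{document}
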